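\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\fl}{\mathfrak{l}}
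\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\wh}{\widehat}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\numberwithin{equation}{section}

\makeatletter
\newcommand{\mylabel}[2]{#2\def\@currentlabel{#2}\label{#1}}
\makeatother

\title[Anticyclotomic towers of CM fields]{On the weak Leopoldt conjecture and the $\mu$-invariant in anticyclotomic towers of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and let $K$ be a CM field of degree at least $4$. Let $K_\infty$ be the anticyclotomic tower of $K$ attached to a non-empty set of $p$-adic primes of its maximal real subfield. We prove the weak Leopoldt conjecture for $LK_\infty/L$, where $L$ is any finite abelian extension of $K$. If $[L:K]$ is prime to $p$ and no $p$-adic prime splits completely in $K_\infty$, we also prove that the $\mu$-invariant of $LK_\infty/L$ vanishes, which is an analogue of the Ferrero--Washington theorem. The field $K$ is not assumed to have a $p$-ordinary CM type. The role of cyclotomic units is played by Heegner points on a Hida family that meets an Eisenstein series of weight zero.
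\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d\ge2$ and let $K$ be a totally imaginary quadratic extension of $F$. We fix an odd prime $p$ and a non-empty set $\cP$ of primes of $F$ above $p$. No condition is imposed on the decomposition of $p$ in $F$ or in $K$. The union of the ring class fields of $K$ whose conductor is supported on $\cP$ contains a unique subfield $K_\infty$ with
\[
\Gamma:=\Gal(K_\infty/K)\cong\Zp^{d_\cP},\qquad d_\cP=\sum_{P\in\cP}[F_P:\Qp].
\]
If $\cP$ contains all the primes above $p$, then $K_\infty$ is the anticyclotomic $\Zp^d$-extension of $K$. If $\cP$ consists of one prime of degree one, then $K_\infty$ is a $\Zp$-extension.

Let $L$ be a finite extension of $K$ and put $L_\infty=LK_\infty$. Write $G_{L_\infty,p}$ for the Galois group of the maximal extension of $L_\infty$ unramified outside $p$. The \emph{weak Leopoldt conjecture} for $L_\infty/L$ asserts that
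\begin{equation}\tag{WL}\label{WL}
H^2(G_{L_\infty,p},\Qp/\Zp)\stackrel{?}{=}0.
\end{equation}
Equivalently, the maximal abelian pro-$p$ quotient of $G_{L_\infty,p}$ has rank $[L:\Q]/2$ over the Iwasawa algebra of $L_\infty/L$. For a $\Zp$-extension, \eqref{WL} says that the Leopoldt defects of the layers are bounded (see \cite[\S10.3]{NSW}).

The weak Leopoldt conjecture is expected for every $\Zp$-extension of a number field. It is a theorem of Iwasawa \cite{Iwa73a} for the cyclotomic one, and Greenberg \cite{Gre78} deduced it for generic ones. For a specified non-cyclotomic tower, it follows from Leopoldt's conjecture for the base field, which Brumer \cite{Bru67} proved for abelian extensions of $\Q$ and of imaginary quadratic fields. In higher degree, transcendence theory gives only upper bounds. For example, if a finite order character of $G_K$ has irreducible induction to $\Q$, its Leopoldt defect is at most $d/3$ by a theorem of Laurent \cite{Lau89} (see also \cite{Mak}). This does not force the defect to vanish when $d\ge3$.

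A related problem concerns the Galois group $X(L_\infty)$ of the maximal unramified abelian pro-$p$ extension of $L_\infty$. It is a finitely generated torsion module over $\Zp[[\Gal(L_\infty/L)]]$ by \cite{Gre73}. We write $\mu(L_\infty/L)=0$ if $X(L_\infty)/p$ is torsion over $\F_p[[\Gal(L_\infty/L)]]$. The $\mu$-invariant vanishes for cyclotomic towers of abelian extensions of $\Q$ by Ferrero--Washington \cite{FW79}, and Gillard \cite{Gil85} and Schneps \cite{Sch87} obtained the analogue for split prime towers over imaginary quadratic fields. These results rest on the explicit units and class number formulas available for such fields.

Over a general CM field, the existing results assume that all the primes of $F$ above $p$ split in $K$ and belong to $\cP$. In that case, Hida \cite{Hid10} computed the $\mu$-invariant of the anticyclotomic Katz $p$-adic $L$-function. Under further hypotheses, the main conjecture proved by Hida--Tilouine \cite{HT94} and Hida \cite{Hid06} transfers this to Iwasawa modules when the branch character is itself anticyclotomic. For other branch characters, Hsieh \cite{Hsi14} proved one divisibility in the main conjecture, but it bounds the Iwasawa module from below.

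In this article, we treat both problems for arbitrary abelian extensions $L/K$. Note that such a field $L$ is usually not a CM field. For the $\mu$-invariant, we use the following condition.
\begin{itemize}
\item[\mylabel{dec}{(dec)}] Every prime of $F$ above $p$ that does not split in $K$ belongs to $\cP$.
\end{itemize}
It says that no prime above $p$ splits completely in $K_\infty/K$. It always holds for the anticyclotomic $\Zp^d$-extension.

\begin{lthm}[Theorem~\ref{thm:WL}]\label{thmA}
The conjecture \eqref{WL} holds for every finite abelian extension $L$ of $K$. In particular, if $d_\cP=1$, the Leopoldt defects of the layers of $L_\infty/L$ are bounded.
\end{lthm}

\begin{lthm}[Theorem~\ref{thm:mu}]\label{thmB}
Assume \ref{dec}. If $L$ is an abelian extension of $K$ of finite degree prime to $p$, then $\mu(L_\infty/L)=0$.
\end{lthm}

The hypothesis on the degree cannot be dropped. Primes outside $\cP$ that are inert in $K/F$ split completely in $K_\infty$, so Iwasawa's construction \cite{Iwa73b} gives cyclic extensions of degree $p$ with positive $\mu$-invariant. This obstruction disappears once the cyclotomic variable is added.

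\begin{lthm}[Theorem~\ref{thm:generic}]\label{thmC}
Let $L/K$ be a finite Galois extension whose Galois group is an extension of an abelian group by a $p$-group. Let $\widetilde K$ be the compositum of the cyclotomic $\Zp$-extension and the anticyclotomic $\Zp^d$-extension of $K$. Then $\mu(LK'/L)=0$ for all $K'$ in a dense open subset of the space of $\Zp$-extensions of $K$ inside $\widetilde K$.
\end{lthm}

Theorem~\ref{thmC} gives $\Zp$-extensions with $\mu=0$ arbitrarily close to the cyclotomic one. It does not decide Iwasawa's conjecture for the cyclotomic $\Zp$-extension itself.

All three results are deduced from Theorem~\ref{thm:main}, which concerns one finite order character $\varphi$ of $G_K$. We obtain an Euler system for $\varphi$ from a congruence between cusp forms and Eisenstein series. After stabilization at two auxiliary primes, the Eisenstein series of weight zero attached to $\varphi|_F$ lies on a cuspidal Hida family. The ordinary Tate module of a tower of Shimura curves therefore has a quotient of rank one, to which we project the Heegner points. The Galois group acts on this quotient by one of two characters, and only one of them leads to $\varphi$. We exclude the other by showing that its Euler system would contradict the global Euler characteristic formula.

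The argument draws on several sources. The removal of constant terms is modelled on Wiles \cite{Wil90}, and the level raising on Ribet \cite{Rib84} and Taylor \cite{Tay89}. Heegner points in Hida families are due to Howard \cite{How07}, and to Fouquet \cite{Fou13} over totally real fields. We prove their non-triviality by the method of Cornut and Vatsal \cite{Cor02,CV05,CV07}. This requires a version of Ihara's lemma \cite{Iha75} at an Eisenstein prime, which we deduce from a case of the congruence subgroup property due to Prasad--Rapinchuk \cite{PR16}. The descent is the first step of the method of Thaine \cite{Tha88} and Kolyvagin \cite{Kol90}. Over imaginary quadratic fields, Vatsal \cite{Vat05} and Castella--Grossi--Lee--Skinner \cite{CGLS22} used the Iwasawa theory of characters to study modular curves and Heegner points at Eisenstein primes. Here the information passes in the opposite direction.

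\section{Notation}\label{sec:notation}

We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$. Let $\cO$ be the ring of integers of a finite extension of $\Qp$, with uniformizer $\varpi$ and residue field $\F$. We enlarge $\cO$ whenever necessary. A hat denotes finite ad\`eles. The reciprocity maps send uniformizers to arithmetic Frobenius elements, and we use them to identify Galois characters with id\`ele class characters. We write $\varepsilon$ for the cyclotomic character, $\omega$ for the Teichm\"uller character, and $c\in G_F$ for a complex conjugation. If $S$ is a set of primes of $F$, then $G_{K,S}$ is the Galois group of the maximal extension of $K$ unramified outside $S$.

For a prime $v$ of $F$, let $O_v$ and $O_{K,v}$ be the maximal orders of $F_v$ and $K_v=K\otimes_FF_v$. The subscript $p$ denotes the product over $v\mid p$. We put
\[
K_v^0=\begin{cases}F_v^\times O_{K,v}^\times&\text{if $v$ splits in $K$,}\\ K_v^\times&\text{otherwise.}\end{cases}
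\]
The group $\Gamma$ is the quotient of $\wh K^\times/K^\times\wh F^\times\prod_{v\notin\cP}O_{K,v}^\times$ by its finite torsion subgroup. Let
\[
\Lambda=\cO[[\Gamma]],\qquad \Omega=\F[[\Gamma]],
\]
and let $\Psi\colon G_K\to\Gamma\subset\Lambda^\times$ be the tautological character. It satisfies $\Psi^c=\Psi^{-1}$. For a character $\Theta$, we put $\Theta^*=\varepsilon\Theta^{-1}$.

\begin{lemma}\label{lem:basic}
Let $\cR\in\{\Lambda,\Omega\}$, let $\Theta\colon G_K\to\cR^\times$ be a character, and let $u$ be a prime of $K$ above $v$.
\begin{itemize}
\item[(a)] If $v\in\cP$ or if $v$ splits in $K$, then $\Psi$ is non-trivial on $G_{K_u}$.
\item[(b)] If $\Theta^*$ is non-trivial on $G_{K_u}$, then $H^2(K_u,\cR(\Theta))$ is torsion. If $u\nmid p$, the rank of $H^1(K_u,\cR(\Theta))$ is the number of characters in the pair $(\Theta,\Theta^*)$ that are trivial on $G_{K_u}$.
\item[(c)] Let $G$ be a closed subgroup of $G_K$ and $R$ a quotient of $\cR$. If a cocycle $z\colon G\to R(\Theta)$ vanishes on the commutator subgroup, then its class is killed by $\Theta(\sigma)-1$ for every $\sigma\in G$. If $R=\cR$ and the class of $z$ is torsion, then $z$ vanishes on the commutator subgroup.
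\end{itemize}
\end{lemma}

\begin{proof}
The map $\prod_{P\in\cP}O_{K,P}^\times/O_P^\times\to\Gamma$ has finite kernel, which proves (a) for $v\in\cP$. If $v\notin\cP$ splits, write $u^h=(\beta)$. No power of $\beta$ lies in $F$, so the Frobenius of $u$ has infinite order in $\Gamma$. Part (b) follows from local duality and the local Euler characteristic formula. A cocycle on an abelian group satisfies $(\Theta(\sigma)-1)z(g)=(\Theta(g)-1)z(\sigma)$, which gives the first half of (c). The second half holds because coboundaries vanish on commutators and $\cR$ is a domain.
\end{proof}

From now until the end of \S\ref{sec:H2}, we fix a character $\varphi\colon G_K\to\cO^\times$ of finite order. Let $S_\varphi$ be the set of primes of $F$ that divide $p$ or lie below a prime where $\varphi$ ramifies. The character $\xi=\varphi|_{\wh F^\times}$ is totally even. Let $\xi'$ be its part of $p$-power order and define
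\[
\eta_1=\xi\,\xi'^{-1/2}\omega^{-1},\qquad \eta_2=\varepsilon\,\xi'^{-1/2}\omega^{-1},\qquad \psi=\xi\,\xi'^{-1}\omega^{-2},\qquad \lambda=\varphi\cdot\eta_1^{-1}|_{G_K}.
\]
The characters $\eta_1$ and $\lambda$ have finite order, and $\psi$ has order prime to $p$. We have
\begin{equation}\label{eq:chars}
\eta_1\eta_2=\varepsilon\psi,\qquad \lambda|_{\wh F^\times}=\psi^{-1},\qquad \eta_1\lambda=\varphi,\qquad \eta_2\lambda=\varepsilon(\varphi^c)^{-1}.
\end{equation}

We choose two primes $v_1,v_2\notin S_\varphi$ that split in $K$ and satisfy $\xi(v_i)=1$. If $d$ is even, we also choose a prime $w\notin S_\varphi$ whose Frobenius is $c$ in the abelian extension of $F$ generated by $K$, $\mu_p$ and the field cut out by $\xi$. Then $w$ is inert in $K$, and
\begin{equation}\label{eq:w}
\psi(w)=1,\qquad \eta_1(w)=-1,\qquad\eta_2(w)=-Nw.
\end{equation}
If $d$ is odd, all conditions involving $w$ are to be ignored. Put $S=S_\varphi\cup\{v_1,v_2,w\}$.

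\begin{defn}
For $n\ge1$, let $\cL_n$ be the set of primes $\ell\notin S$ of $F$ whose Frobenius is $c$ in the extension generated by $K$, $\mu_{p^n}$ and the field cut out by $\xi$.
\end{defn}

A prime $\ell\in\cL_n$ is inert in $K$, satisfies \eqref{eq:w} in place of $w$, and has $N\ell\equiv-1\pmod{p^n}$. We write $\fl$ for the prime of $K$ above $\ell$, $k_\fl$ for its residue field, and $\Fr$ for a Frobenius element at $\ell$. The characters $\lambda$ and $\Psi$ are trivial on $G_{K_\fl}$.

\section{Eisenstein quotients of Jacobians of Shimura curves}

In this section, we show that one of the characters $\eta_1,\eta_2$ is a quotient of the ordinary Tate module of a tower of Shimura curves.

\subsection{A cuspidal Hida family through an Eisenstein series}

Let $\fn$ be $v_1v_2$ times the conductor of $\xi$, and let $\fn_0$ be its prime-to-$p$ part. Let $\mathbf h$ be the inverse limit over $r$ of the ordinary Hecke algebras over $\cO$ of the Hilbert cusp forms of parallel weight $2$ and level $\Gamma_1(\fn_0p^r)$. By \cite[\S3]{Hid88}, the ring $\mathbf h$ is noetherian, the classical points of weight $2$ are Zariski dense in each of its irreducible components, and the ordinary cuspidal Hecke algebra of any parallel weight $k\ge2$ and level $\Gamma_1(\fn_0p^r)$ is a quotient of $\mathbf h$. The central characters in weight $2$ interpolate to a character $\mathbf z\colon\wh F^\times\to\mathbf h^\times$, with $N\ell\cdot\mathbf z(\ell)=T(\ell)^2-T(\ell^2)$ for $\ell\nmid\fn p$.

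\begin{proposition}\label{prop:eis}
There is a continuous $\cO$-algebra homomorphism $\theta_0\colon\mathbf h\to\cO$ such that $\theta_0\circ\mathbf z=\xi\varepsilon^{-2}$ and
\[
\theta_0(T(\ell))=1+\xi(\ell)N\ell^{-1}\quad(\ell\nmid\fn p),\qquad \theta_0(T(P))=1\quad(P\mid p).
\]
\end{proposition}

\begin{proof}
Let $k$ run through multiples of $p-1$ that tend to $\infty$ in $\mathbb R$ and to $0$ in $\Zp$. Let $E_k$ be the Eisenstein series of weight $k$ with coefficients $c(\fm,E_k)=\sum_{\mathfrak r\mid\fm}\xi(\mathfrak r)N\mathfrak r^{k-1}$. Put
\[
E_k^\flat=E_k-E_k|v_1-E_k|v_2+E_k|v_1v_2,
\]
where $c(\fm,E_k|\mathfrak a)=c(\fm/\mathfrak a,E_k)$. The coefficients of $E_k^\flat$ converge $p$-adically, uniformly in $\fm$. Their limits $c(\fm)$ satisfy the Hecke relations of level $\fn p$, with the eigenvalues given in the statement.

We use the formula for normalized constant terms in \cite[\S4]{DK21}. At any cusp, the constant term of $E_k$ is $0$ or a root of unity times $2^{-d}L(1-k,\xi)$. Since $\xi(v_i)=1$, the operation $|v_i$ multiplies it by $1$ or by $Nv_i^{-k}$, according to the position of the cusp at $v_i$. Every non-zero constant term of $E_k^\flat$ is therefore a root of unity times
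\[
2^{-d}L(1-k,\xi)(1-Nv_1^{-k})(1-Nv_2^{-k}).
\]
By Deligne--Ribet \cite{DR80}, $kL(1-k,\xi)$ is $p$-adically bounded. Each of the last two factors is divisible by $k$ in $\Zp$. Thus the constant terms of $E_k^\flat$ tend to $0$.

The $p$-adic zeta function of $F$ has finitely many zeros, so we can fix a multiple $k_1\ge4$ of $p-1$ such that $\zeta_F(1-k+k_1)$ has a non-zero $p$-adic limit. Let $G_{k-k_1}$ be the Eisenstein series of level one and weight $k-k_1$ whose normalized constant terms are all $1$. Its coefficients are bounded as $k$ varies. Since $k_1>2$ is even, there is an Eisenstein series $h_k$ of weight $k_1$, level $\fn$ and character $\xi$ with the same normalized constant terms as $E_k^\flat$. It lies in a fixed finite-dimensional space and depends linearly on these constant terms, so its coefficients tend to $0$ uniformly.

Hence $E_k^\flat-h_kG_{k-k_1}$ is a cusp form whose coefficients converge uniformly to $c(\fm)$. The same is true of its ordinary projection, since $c(P\fm)=c(\fm)$ for $P\mid p$. It follows that $T(\fm)\mapsto c(\fm)$ defines a homomorphism $\mathbf h\to\cO/p^m$ for every $m$.
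\end{proof}

\subsection{Review on Shimura curves}\label{sec:curves}

Let $B$ be a quaternion algebra over $F$ that is split at exactly one real place, ramified at $w$ if $d$ is even, and split at all other finite primes. Fix an embedding $K\hookrightarrow B$. For $v\ne w$, we identify $B_v$ with $M_2(F_v)$ so that $O_{K,v}\subset M_2(O_v)$. We arrange that $K_v$ is diagonal if $v\nmid p$ splits in $K$, and that $O_{K,p}=O_p+O_pj$ for a matrix $j$ with upper right entry $1$.

We define $V^p=\prod_{v\nmid p}V_v$ as follows.
\begin{itemize}
\item If $v\notin S$, then $V_v=\GL_2(O_v)$.
\item The group $V_{v_i}$ is the Iwahori subgroup, and $V_w$ is the unit group of the maximal order of $B_w$.
\item If $v\in S_\varphi$ and $v\nmid p$, then $V_v=\ker(\lambda|_{O_{K,v}^\times})\cdot V_v'$. Here $V_v'\subset\GL_2(O_v)$ is an open subgroup normalized by $K_v^0$, with $\lambda$ trivial on $V_v'\cap K_v^\times$. It will be taken sufficiently small in the proof of Proposition~\ref{prop:quotient}.
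\end{itemize}
For $r\ge2$, put
\[
V_{p,r}=\{g\in\GL_2(O_p):g\equiv\smat1*01\bmod p^r\},\qquad V_r=ZV^pV_{p,r},
\]
where $Z=\ker\psi\subset\wh F^\times$. Let $X_r/F$ be the projective Shimura curve of level $V_r$ and let $J_r$ be its Jacobian. The congruence condition at $p$ rules out elliptic points. Let $z_0$ be the fixed point of $K^\times$ in the upper half plane. We normalize the canonical model so that $t\in\wh K^\times$ acts on CM points, through reciprocity, by $[z_0,g]\mapsto[z_0,tg]$.

Hecke operators act on divisors by right translation. We use the operators $T_\ell$ for $\ell\notin S$, the translations by $z\in\wh F^\times$ and by $t\in K_v^0$ for $v\in S_\varphi$ prime to $p$, and
\[
U_a=\sum_{b\in O_p/aO_p}\smat ab01\qquad(a\in O_p\cap F_p^\times).
\]
Let $\cH$ be the abstract commutative $\cO[[O_p^\times]]$-algebra on these operators, where a unit $a$ acts as $U_a$. Let $\theta\colon\cH\to\cO$ be given by
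\[
\theta(T_\ell)=\eta_1(\ell)+\eta_2(\ell),\qquad\theta(z)=\psi(z),\qquad\theta(t)=\lambda(t)^{-1},\qquad\theta(U_a)=\eta_2(a).
\]
Let $e=\lim U_p^{m!}$ and put
\[
\bT_r=e(T_pJ_r\otimes\cO),\qquad\bT_\infty=\varprojlim\bT_r.
\]
On $H_0$, the operator $U_p$ is $p^d$ times a permutation. So $e$ kills $H_0$, and for a point $x$ the class $e[x]\in\Pic(X_r)\otimes\cO$ has degree zero on every component. We use the following standard facts.

\begin{itemize}
\item[(S1)] \emph{Control} \cite{Hid89}. Deepening the congruence condition on the lower left entry at $p$ does not change $eH_1$. For a Galois cover whose group commutes with $U_p$, the module $eH_1$ of the base is the module of coinvariants of $eH_1$ of the cover, because $e$ kills $H_0$. Thus the maps $\bT_\infty\to\bT_r$ are surjective and $\bT_\infty$ is finitely generated over $\cO[[O_p^\times]]$. The same holds for $eH_0$ of a definite quaternion algebra.

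\item[(S2)] \emph{Galois action} \cite{Car86b,Wil88}. The representation $\bT_r\otimes\overline\Q_p$ is a sum of the Galois representations of nearly ordinary cusp forms of weight $2$. For $v\mid p$, there is a saturated submodule $\bT_r^+$, stable under $G_{F_v}$ and $\cH$, such that $G_{F_v}$ acts on $\bT_r/\bT_r^+$ through its abelianization. An inertia element $\sigma$ with image $a\in O_v^\times$ acts on $\bT_r/\bT_r^+$ by $U_a$, and on $\bT_r^+$ by $\varepsilon(\sigma)\diag(a,a)U_a^{-1}$.

\item[(S3)] \emph{Reduction} (\cite[\S\S9--11]{Car86a}, \cite[\S10]{Jar99}, \cite[\S3]{CV05}). The curve $X_r$ has good reduction at $\ell\notin S$. The correspondence $T_\ell$ on the special fibre contains the graph of Frobenius, and $\Fr^2-T_\ell\Fr+N\ell\,S_\ell=0$ on $\bT_r$, where $S_\ell$ is translation by a uniformizer of $F_\ell$.

Suppose that $\ell\in\cL_n$, so that $S_\ell=1$. The components and the supersingular points of the special fibre are then defined over $k_\fl$. The supersingular points form the set $D^\times\backslash\wh D^\times/V_r^\ell O_{D,\ell}^\times$, where $D\supset K$ is the definite quaternion algebra ramified at $\ell$ that agrees with $B$ at the other finite primes. Frobenius acts on this set through a uniformizer of $D_\ell$. For $t\in\wh K^\times$ and $g\in B_p^\times$, the point $[z_0,tg]$ reduces to the class of $tg$. The special fibre of the curve with additional level $\Gamma_0(\ell)$ consists of two copies of that of $X_r$, a supersingular point $y$ of the first being glued to $\Fr(y)$ on the second. On the two copies, the degeneracy maps are $\beta_1=(\mathrm{id},\Fr)$ and $\beta_2=(\Fr,\mathrm{id})$.
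\end{itemize}

\subsection{Construction of the quotient}

\begin{proposition}\label{prop:quotient}
If the groups $V_v'$ are small enough, there exist $\eta\in\{\eta_1,\eta_2\}$ and a continuous $G_F$-equivariant surjection
\[
q\colon\bT_\infty\longrightarrow\cO(\eta)
\]
such that $q(hx)=\theta(h)q(x)$ for all $h\in\cH$.
\end{proposition}

\begin{proof}
Let $\II$ be the quotient of $\mathbf h$ by a minimal prime contained in $\ker\theta_0$. Let $\nu\colon\wh F^\times\to\II^\times$ be the inverse square root of the pro-$p$ part of $\mathbf z$. Then $\theta_0\circ\nu=\eta_2$ and $\mathbf z\nu^2=\psi$. Define $\theta_\II\colon\cH\to\II$ by
\[
T_\ell\mapsto\nu(\ell)T(\ell),\qquad z\mapsto\psi(z),\qquad t\mapsto\lambda(t)^{-1},\qquad U_a\mapsto\nu(a)T(aO_p).
\]
We have $\theta=\theta_0\circ\theta_\II$.

Take a point of weight $2$ of $\II$, and let $\pi$ be its automorphic representation twisted by the specialization of $\nu$. The central character of $\pi$ is $\psi$. For $v\nmid p$, the character $\mathbf z\colon O_v^\times\to\II^\times$ has finite order, so it equals its specialization $\xi|_{O_v^\times}$ at $\theta_0$. In particular, $\pi_{v_i}$ has an Iwahori-fixed vector.

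Let $v\in S_\varphi$ with $v\nmid p$. Before twisting, the level at $v$ equals the conductor of the central character. So $\pi_v$ is a principal series whose restriction to $\GL_2(O_v)$ does not depend on $\pi$. It contains a non-zero vector on which $K_v^0$ acts by $\lambda^{-1}$. This is seen in the Kirillov model if $v$ splits, and in the induced model otherwise, since $K_v^\times/F_v^\times$ then acts simply transitively on $\mathbb P^1(F_v)$. In the split case the condition involves only $\GL_2(O_v)$. In the non-split case the $\lambda^{-1}$-eigenspace of $O_{K,v}^\times$ has dimension at most $2$. We may therefore choose $V_v'$ so that, for every $\pi$, it fixes such a vector.

\emph{Suppose that $d$ is odd.} By the Jacquet--Langlands correspondence, every weight $2$ specialization of $\theta_\II$ occurs in some $\bT_r$. By Zariski density, $\theta_\II$ kills the annihilator of $\bT_\infty$, and so does $\theta$. By (S1) and Nakayama's lemma,
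\begin{equation}\label{eq:support}
\bT_\infty\otimes_{\cH,\theta}\cO[1/p]\ne0.
\end{equation}

\emph{Suppose that $d$ is even.} Consider the definite quaternion algebra that is split at all finite primes. Let $\bM_r$ and $\bM_r'$ be its modules $eH_0$ at the level that agrees with $V_r$ away from $w$ and is $\GL_2(O_w)$, respectively the Iwahori subgroup, at $w$. Adjoin $T_w$ to $\cH$ and argue as above. We get a non-zero continuous $\theta$-equivariant map $q_0\colon\varprojlim\bM_r\to\cO$, and $q_0\circ T_w=-(1+Nw)q_0$ by \eqref{eq:w}.

The two degeneracy maps give $\beta_*\colon\bM_r'\to\bM_r^2$ and $\beta^*\colon\bM_r^2\to\bM_r'$. Modulo $\varpi$, an element of the kernel of $\beta^*$, or of the transpose of $\beta_*$, is a pair of $\SL_2(F_w)$-invariant functions. By strong approximation, these factor through the reduced norm, so they are killed by $e$. Thus $\beta_*$ is surjective and $\beta^*$ has saturated image.

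If \eqref{eq:support} fails, there is $h\in\cH$, not involving $T_w$, that kills every $\bT_r$ and has $\theta(h)\ne0$. By the Jacquet--Langlands correspondence, $h$ kills the $w$-new part of $\bM_r'[1/p]$. Hence $h\bM_r'\subset\beta^*\bM_r^2$, and
\[
h\bM_r^2\subset\beta_*\beta^*\bM_r^2=\begin{pmatrix}Nw+1&T_w\\T_w&Nw+1\end{pmatrix}\bM_r^2.
\]
The map $(q_0,q_0)$ kills the image of this matrix. Working modulo $p^m$ with $r$ large, we obtain $\theta(h)q_0=0$, a contradiction. So \eqref{eq:support} holds for all $d$.

By (S3) and Chebotarev's theorem, $(g-\eta_1(g))(g-\eta_2(g))=0$ on the finite-dimensional space \eqref{eq:support} for all $g\in G_F$. Enlarge $\cO$ and take an absolutely irreducible quotient. The normal subgroup $\ker\eta_1\cap\ker\eta_2$ acts unipotently on it, hence trivially by Kolchin's theorem. So the quotient is a character $\eta$ with $\eta(g)\in\{\eta_1(g),\eta_2(g)\}$ for all $g$. A group is not the union of two proper subgroups, so $\eta\in\{\eta_1,\eta_2\}$. The resulting map on $\bT_\infty$ is continuous by (S1), and we scale it to be onto $\cO$.
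\end{proof}

We fix $q$ and $\eta$. Corollary~\ref{cor:orientation} will show that $\eta=\eta_1$, but until then we allow both possibilities. For $r$ large in terms of $n$, the reduction of $q$ modulo $p^n$ factors through a map $q_n\colon\bT_r\to\cO/p^n$. We put
\[
\Theta=\eta\lambda\Psi\colon G_K\to\Lambda^\times.
\]

\section{Heegner classes on the Eisenstein quotient}

We now construct a class in $H^1(G_{K,S},\Lambda(\Theta))$ and prove that it is not torsion.

\subsection{Construction of the class}

Let $s=\diag(p,1)\in B_p^\times$ and $x_r=[z_0,s^r]\in X_r$. An element $x+yj$ of $K_p^\times$ lies in $s^rV_{p,r}s^{-r}$ if and only if $x\equiv1$ and $y\equiv0$ modulo $p^r$. So $x_r$ is defined over the class field $M_r$ of
\[
K^\times Z\,(\wh K^\times\cap V^p)(1+p^rO_{K,p}).
\]
This field is unramified over $K$ outside $S$, and the primes above $w$ and above $\cL_1$ split completely in it. We will use the following observation several times.
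\begin{equation}\label{eq:units}
\text{\parbox{0.8\textwidth}{If $\beta\in K^\times$ lies in $K_v^0$ for all $v$, and in $F_P^\times(1+p^2O_{K,P})$ for some $P\mid p$, then $\beta\in F^\times$.}}
\end{equation}
Indeed, $\beta/\beta^c$ is then a root of unity congruent to $1$ modulo $p^2O_{K,P}$.

By \eqref{eq:units}, the group $\Gal(M_{r+1}/M_r)$ is represented by the elements $1+p^ryj$ with $y\in O_p/p$. A matrix computation gives
\begin{equation}\label{eq:norm}
(1+p^ryj)\,s^{r+1}\in s^r\smat py01V_{p,r}.
\end{equation}
So the trace of $x_{r+1}$ from $M_{r+1}$ to $M_r$ maps to $U_px_r$ on $X_r$. Let $y_r\in H^1(M_r,\bT_r)$ be $U_p^{-r}$ applied to the Kummer class of $e[x_r]$.

\begin{defn}
Let $R$ be a finite quotient of $\Lambda$ killed by $p^n$. For large $r$, the character $\lambda\Psi$ is trivial on $G_{M_r}$ as a character with values in $R^\times$. So $q_n(y_r)$ defines a class in $H^1(M_r,R(\Theta))$. By \eqref{eq:norm}, the class $\cor_{M_r/K}q_n(y_r)$ does not depend on $r$. We write
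\[
\kappa\in H^1(G_{K,S},\Lambda(\Theta))
\]
for the inverse limit of these classes.
\end{defn}

Let $\ell\in\cL_n$. Kummer theory identifies $e(J_r(k_\fl)\otimes\cO)$ with $\bT_r/(\Fr^2-1)$, and $q_n$ factors through this quotient. For a supersingular point $y$, we put $f_\ell(y)=q_n(e[y])$. This defines a function
\[
f_\ell\colon D^\times\backslash\wh D^\times\longrightarrow\cO/p^n,
\]
independent of $r$. It is an eigenvector, with eigenvalues $\theta$, for the operators of $\cH$ away from $\ell$. Since $q_n$ is $G_F$-equivariant, a uniformizer of $D_\ell$ acts on it by $\pm1$.

Let $C_r=\wh K^\times/K^\times\wh F^\times(1+p^rO_{K,p})\prod_{v\nmid p}O_{K,v}^\times$ and $\alpha=\theta(U_p)$. By \eqref{eq:norm}, we may define
\[
\vartheta_\ell=\lim_r\ \alpha^{-r}\sum_{t\in C_r}\lambda(t)f_\ell(ts^r)\Psi(t)\in\Lambda/p^n.
\]
The kernel of $\Gal(M_r/K)\to C_r$ is a quotient of $\psi(\wh F^\times)\times\prod_{v\nmid p}\lambda(O_{K,v}^\times)$. Its order $h_0$ is therefore independent of $r$ for large $r$, and it is prime to $p$ if the order of $\varphi$ is. Since $\fl$ splits completely in $M_r$, (S3) gives
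\begin{equation}\label{eq:loc}
\kappa(\Fr^2)\equiv h_0\,\vartheta_\ell\pmod{p^n}.
\end{equation}
The left side does not depend on the choice of cocycle, as $\Theta(\Fr^2)\equiv1\pmod{p^n}$.

\subsection{Ihara's lemma}

Let $\mathbf H=\varinjlim_VH^1(X_V(\mathbb C),\F)$, where $V$ runs over the compact open subgroups of $\wh B^\times$. It is a smooth representation of $\wh B^\times$. For large $r$, we regard $\bar q=q\bmod\varpi$ as a non-zero element of $eH^1(X_r(\mathbb C),\F)$.

\begin{lemma}\label{lem:noncong}
The image of $\bar q$ in $\mathbf H$ is non-zero.
\end{lemma}

\begin{proof}
Let $N_0=\smat1{O_p}01$. By (S1), the class $\bar q$ remains non-zero in the limit over the levels containing $N_0$. The kernel of the map from this limit to $\mathbf H$ is $H^1(N_0,\mathbf H^0)$, where $\mathbf H^0=\varinjlim H^0(X_V(\mathbb C),\F)$. The group $N_0$ acts trivially on $\mathbf H^0$, so this kernel is $\Hom(O_p,\mathbf H^0)$. The operator $U_p$ acts on it by conjugation by $s$, followed by corestriction from $pO_p$ to $O_p$. The transfer $O_p\to pO_p$ is multiplication by $p^d$. Hence $U_p\chi=p^{d-1}\,s\circ\chi$, which is zero because $d\ge2$. As $U_p\bar q=\alpha\bar q$ with $\alpha$ a unit, $\bar q$ does not lie in the kernel.
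\end{proof}

Let $B^1$ be the algebraic group of elements of reduced norm one. The Margulis--Platonov conjecture is known for $B^1$ (see \cite[Chapter~9]{PR94}). The following is therefore a special case of the theorem of \cite{PR16} on generalized arithmetic progressions.

\begin{theorem}[Prasad--Rapinchuk]\label{thm:CSP}
Let $W$ be a set of primes of $F$ at which $B$ is split. Suppose that $W$ contains all but finitely many of the primes with a given Frobenius class in some finite Galois extension of $F$. Then every subgroup of finite index in a $W$-arithmetic subgroup of $B^1(F)$ is a congruence subgroup.
\end{theorem}

\begin{lemma}\label{lem:CSP}
If $\chi\in\mathbf H$ is invariant under $\SL_2(F_\ell)$ for all $\ell\in\cL_n$, then $\chi=0$.
\end{lemma}

\begin{proof}
The hypothesis also holds for the translates of $\chi$, so it is enough to show that $\chi$ vanishes on the tower of neutral components. By Chevalley's theorem on units, this tower is cofinal with the quotients of the upper half plane by the congruence subgroups of $B^1(F)$. Thus $\chi$ is given by a homomorphism from such a subgroup to $\F$. Let $\mathcal G$ be the completion of $B^1(F)$ with respect to all its arithmetic subgroups, and let $C$ be the kernel of $\mathcal G\to B^1(\wh F)$. We must show that $\chi(C)=0$.

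Put $W=\cL_n$. The stabilizer of $\chi$ contains an open subgroup $G_W\times V$ of $B^1(\wh F)$. Here $G_W$ is the restricted product of the groups $\SL_2(F_\ell)$ for $\ell\in W$, and $V$ is compact. Dividing the inverse image of this subgroup in $\mathcal G$ by $\ker(\chi|_C)$, we obtain a central extension
\[
1\longrightarrow\chi(C)\longrightarrow\mathcal E\longrightarrow G_W\times V\longrightarrow1.
\]
The $W$-arithmetic group $\Delta=B^1(F)\cap(G_W\times V)$ is dense in $\mathcal E$.

For $\ell\in W$, the field $F_\ell$ contains no root of unity of order $p$. By Moore's theorem \cite{Moo68}, every central extension of $\SL_2(F_\ell)$ by a finite $p$-group splits. Since $\SL_2(F_\ell)$ is perfect, the splitting is unique, and its image commutes with the inverse images of the other factors. For almost all $\ell$, the group $\SL_2(O_\ell)$ is perfect, so the splitting agrees on it with a fixed continuous splitting over a compact open subgroup. Hence $\mathcal E=G_W\times\widetilde V$, where $\widetilde V$ is the inverse image of $V$.

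The profinite group $\widetilde V$ is therefore a quotient of the profinite completion of $\Delta$. By Theorem~\ref{thm:CSP}, this completion maps isomorphically to $V$. So $\widetilde V=V$ and $\chi(C)=0$.
\end{proof}

\begin{proposition}\label{prop:ihara}
For every $n$, there is $\ell\in\cL_n$ with $f_\ell\not\equiv0\pmod\varpi$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:noncong} and \ref{lem:CSP}, it suffices to show that $\bar q$ is $\SL_2(F_\ell)$-invariant whenever $f_\ell\equiv0\pmod\varpi$.

Since $\Fr^2$ fixes $\bar q$, this class comes from an $\F$-torsor $\cT$ on the special fibre of $X_r$ over $k_\fl$. For rational points $y,y'$ on the same component, the Frobenius elements of $\cT$ at $y$ and $y'$ differ by $\pm\bar q([y]-[y'])$. As $f_\ell\equiv0$, the Frobenius is constant on the supersingular points of each component. After twisting $\cT$ by a constant torsor on each component, we may assume that it is trivial at all supersingular points.

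Put $\cT'=\Fr^*\cT$. On the two copies in (S3), the torsors $\beta_1^*\cT$ and $\beta_2^*\cT'$ restrict to
\[
(\cT,\Fr^*\cT)\qquad\text{and}\qquad((\Fr^2)^*\cT,\Fr^*\cT).
\]
On the first copy, the Frobenius of $\cT$ over $k_\fl$ is an isomorphism $\cT\to(\Fr^2)^*\cT$, which is the identity on the supersingular fibres. It therefore glues with the identity on the second copy. By proper base change, $\beta_1^*\bar q=\beta_2^*\bar q'$ for some class $\bar q'$ on $X_r(\mathbb C)$. So the image of $\bar q$ in $\mathbf H$ is fixed by two adjacent maximal compact subgroups of $\GL_2(F_\ell)$. The group that they generate contains $\SL_2(F_\ell)$.
\end{proof}

\subsection{Non-triviality of the class}

Fix $\ell\in\cL_n$. Let $\Pi$ be the smooth representation of $\wh D^\times$ on the locally constant functions $D^\times\backslash\wh D^\times\to\cO/p^n$. Let $v\mid p$ and define characters of $F_v^\times$ by $\delta_1=\eta_2$ and $\delta_2=\psi\eta_2^{-1}$. We call $f\in\Pi$ \emph{ordinary at $v$} if it is fixed by $\smat1{O_v}01$, the centre $F_v^\times$ acts on it by $\psi$, and $U_af=\delta_1(a)f$ for all non-zero $a\in O_v$. For example, $f_\ell$ is ordinary at every $v\mid p$.

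If $f$ factors through the reduced norm and is ordinary at $v$, then $f=0$, since $U_af$ is divisible by $\#(O_v/a)$. Choose $a_v\in O_v^\times$ such that $b_v=\delta_1(a_v)-\delta_2(a_v)\in\cO$ is non-zero. Let $s_v$ be the component of $s$ at $v$.

\begin{lemma}\label{lem:local}
Let $f$ be ordinary at $v$ and let $H_v$ be an open subgroup of $K_v^0$ containing $F_v^\times$. For large $r$, the function
\[
I_vf=\delta_1(p)^{-r}\sum_{t\in H_v/F_v^\times(1+p^rO_{K,v})}\lambda(t)\,ts_v^rf
\]
does not depend on $r$. If $I_vf=0$, then $b_vf=0$. If moreover $H_v\ne K_v^\times$, then $f=0$.
\end{lemma}

\begin{proof}
Let $\varpi^m\cO$ be the annihilator of $f$. We may assume that $m\ge1$. Let $\mathcal I$ be the space of locally constant functions $\Phi\colon\GL_2(F_v)\to\cO/\varpi^m$ with
\[
\Phi\left(\smat a0*{a'}g\right)=\delta_1(a)\delta_2(a')\Phi(g).
\]
We regard the support of $\Phi$ as a subset of $\mathbb P^1(F_v)$, the point $x\in F_v$ corresponding to $\smat1x01$. The functions vanishing at $\infty$ are then the compactly supported functions on $F_v$. The adjunction between parabolic induction and ordinary parts \cite[Theorem~4.4.6]{Eme10} gives a $\GL_2(F_v)$-equivariant map $\iota\colon\mathcal I\to\Pi$ with $\iota(1_{O_v})=f$.

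We claim that $\iota$ is injective on the functions vanishing at any given point. By translation, we may take this point to be $\infty$. If the claim fails, the kernel contains a non-zero function that is killed by $\varpi$ and supported on some $p^{-i}O_v$. Its translates by the pro-$p$ group $p^{-i}O_v$ span a finite $p$-group, which has a non-zero fixed vector. So the kernel contains $\varpi^{m-1}1_{p^{-i}O_v}$. Applying $s_v^i$ gives $\varpi^{m-1}f=0$, a contradiction.

We have $\delta_1(p)^{-r}s_v^r1_{O_v}=1_{p^rO_v}$. The group $K_v^\times/F_v^\times$ acts freely on the orbit of $0$, and $p^rO_v$ is the orbit of $0$ under $1+p^rO_{K,v}$. Hence $I_vf=\iota(\Phi)$, where $\Phi$ is supported on the $H_v$-orbit of $0$ and equals $\lambda^{-1}$ on $H_v$. This does not depend on $r$.

If $H_v\ne K_v^\times$, the orbit is a proper subset of $\mathbb P^1(F_v)$, so $\iota(\Phi)\ne0$ by the claim. If $H_v=K_v^\times$, then $v$ is not split and all the values of $\Phi$ are units. The function $\diag(a_v,1)\Phi-\delta_1(a_v)\Phi$ vanishes at $0$, and its value at $\smat0110$ is a unit times $b_v$. If $\iota(\Phi)=0$, the claim shows that $b_v\in\varpi^m\cO$.
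\end{proof}

Fix $P\in\cP$. An element of $\Gal(K^{\mathrm{ab}}/K)$ is called \emph{$P$-rational} if it is the image of an id\`ele whose $P$-component lies in $K^\times F_P^\times$. The following is a special case of \cite[Corollary~2.10]{CV05}.

\begin{theorem}[Cornut--Vatsal]\label{thm:CV}
Let $V\subset\wh D^\times$ be a compact open subgroup. Let $g_1,\dots,g_m\in\wh K^\times$ be pairwise distinct modulo $P$-rational elements, and let $A\subset\wh K^\times$ be the inverse image of a compact open subset of $\Gal(K^{\mathrm{ab}}/K)$. For all large $i$, the set
\[
\{(ag_1s_P^i,\dots,ag_ms_P^i):a\in A\}\subset(D^\times\backslash\wh D^\times/V)^m
\]
is a union of fibres of the reduced norm map to $(F_+^\times\backslash\wh F^\times/\nrd V)^m$.
\end{theorem}

Let $b_0$ be the product of the $b_v$ over the primes $v\mid p$ that lie outside $\cP$ and do not split in $K$. It does not depend on $n$ or $\ell$, and $b_0=1$ under \ref{dec}.

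\begin{proposition}\label{prop:theta}
If $b\in\cO$ and $b\,\vartheta_\ell=0$, then $bb_0f_\ell=0$.
\end{proposition}

\begin{proof}
For $v\notin\cP$, put $H_v=K_v^0$. For $v\in\cP\setminus\{P\}$, choose a proper open subgroup $H_v\subset K_v^0$ containing all the elements of finite order modulo $F_v^\times$. Let $H=\wh F^\times\prod_{v\ne P}H_v\subset\wh K^\times$ and let $N$ be the kernel of $\wh K^\times\to\Gamma$. The group $NH/K^\times H$ is finite. Choose representatives $g_1=1,g_2,\dots,g_m$ in $N$.

These are pairwise distinct modulo $P$-rational elements. Indeed, a $P$-rational element of $N$ is congruent modulo $K^\times\wh F^\times$ to some $t\in N$ with $t_P=1$. A power of $t$ equals $\beta zu$, with $\beta\in K^\times$, $z\in\wh F^\times$ and $u\in\prod_{v\notin\cP}O_{K,v}^\times$. The component at $P$ shows that $\beta\in F^\times$. The other components then show that $t\in H$.

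For $v\nmid p$, put $I_v=\sum\lambda(t)t$, where $t$ runs over $K_v^0/F_v^\times O_{K,v}^\times$. This is the identity unless $v$ ramifies in $K$. With $I_v$ as in Lemma~\ref{lem:local} for $v\mid p$, put
\[
f'=\Big(\prod_{v\ne P}I_v\Big)(bf_\ell).
\]
This function is ordinary at $P$, and a uniformizer of $D_\ell$ acts on it by $\pm1$.

Regard $b\vartheta_\ell$ as a measure on $\Gamma$. For $a\in\wh K^\times$ and large $i$, evaluate it on the image of $aH(1+p^iO_{K,P})$. By \eqref{eq:units}, the part of the sum over $C_r$ that contributes splits into a sum over the $g_k$ and a product of local sums. The local sum at $v\ne P$ is $I_v$. By \eqref{eq:norm}, the local sum at $P$ is a unit times $s_P^i$. The hypothesis therefore gives
\begin{equation}\label{eq:vanish}
\sum_{k=1}^m\lambda(g_k)f'(ag_ks_P^i)=0\qquad\text{for all }a\in\wh K^\times.
\end{equation}

Apply Theorem~\ref{thm:CV} with $A=\wh K^\times$ and a group $V$ that fixes $f'$. We may move the first point in \eqref{eq:vanish} anywhere in its fibre of the reduced norm while keeping the others fixed. So $f'$ is constant on the fibres above $N_{K/F}(\wh K^\times)\nrd(s_P^i)$. The group $\wh F^\times/F_+^\times N_{K/F}(\wh K^\times)$ has order $2$ and is generated by a uniformizer at the inert prime $\ell$. Translating by a uniformizer of $D_\ell$, we see that $f'$ is constant on all fibres. Since it is ordinary at $P$, we get $f'=0$.

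It remains to remove the operators $I_v$ one at a time. For $v\mid p$, we use Lemma~\ref{lem:local}, at the total cost of the factor $b_0$. Let $v\nmid p$ ramify in $K$. If $v\in S_\varphi$, then $I_v$ acts by $2$. Otherwise $I_v=1+\lambda(t)t$ for a uniformizer $t$ of $K_v$. A $\GL_2(O_v)$-invariant function killed by this operator is also invariant under $t\GL_2(O_v)t^{-1}$, hence under $\SL_2(F_v)$. By strong approximation it factors through the reduced norm, so it vanishes if it is ordinary at $P$. Thus $bb_0f_\ell=0$.
\end{proof}

\begin{corollary}\label{cor:nontorsion}
The class $\kappa$ is not $\Lambda$-torsion. If \ref{dec} holds and $\varphi$ has order prime to $p$, then its image in $H^1(G_{K,S},\Omega(\Theta))$ is not $\Omega$-torsion.
\end{corollary}

\begin{proof}
Choose $n$ with $p^n\nmid h_0b_0$ and take $\ell$ as in Proposition~\ref{prop:ihara}. By Proposition~\ref{prop:theta} and \eqref{eq:loc}, $\kappa(\Fr^2)\ne0$ in $\Lambda/p^n$. If $\Psi(\sigma)\ne1$, then $\Theta(\sigma)-1$ is non-zero in $\Omega$, so it is not a zero divisor in $\Lambda/p^n$. Thus $(\Theta(\sigma)-1)\kappa\ne0$, and $\kappa$ is not torsion by Lemma~\ref{lem:basic}(c).

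Under the additional hypotheses, $h_0b_0$ is a unit. Taking $b=p^n/\varpi$ in Proposition~\ref{prop:theta} shows that $\kappa(\Fr^2)\ne0$ in $\Omega$, and we conclude in the same way.
\end{proof}

\section{Bounds for Galois cohomology and class groups}

\subsection{Derived classes}

If $\eta=\eta_2$, choose for each $v\mid p$ an inertia element $\sigma_v\in G_{F_v}$ on which $\eta_1$ and $\eta_2$ differ. Put $b_1=\prod_{v\mid p}(\eta_1(\sigma_v)-\eta_2(\sigma_v))\in\cO\setminus\{0\}$.

\begin{proposition}\label{prop:derived}
Let $R$ be a finite quotient of $\Lambda$. For all large $n$ and all $\ell\in\cL_n$, there is a cocycle $z\colon G_{K,S\cup\{\ell\}}\to R(\Theta)$ with the following properties.
\begin{itemize}
\item[(a)] We have $z(\tau)=\pm\kappa(\Fr^2)$ in $R$, for a generator $\tau$ of tame inertia at $\fl$.
\item[(b)] If $\eta=\eta_1$, then $z$ is unramified at $w$.
\item[(c)] If $\eta=\eta_2$, then $b_1z$ vanishes on the commutator subgroup of $G_{K_u}$ for all $u\mid p$.
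\end{itemize}
\end{proposition}

\begin{proof}
Take $n$ with $p^nR=0$, take $r$ large, and write $M=M_r$, $\bT=\bT_r$ and $y=y_r$. Let $x'$ be a point of the divisor $T_\ell x_r$. By \eqref{eq:units}, it is defined over a cyclic extension $M'/M$ with group $G=k_\fl^\times/(O_\ell/\ell)^\times$ of order $N\ell+1$. This extension is abelian over $K$, totally ramified above $\ell$ and unramified elsewhere, and the trace of $x'$ is $T_\ell x_r$. All the conjugates of $x'$ over $M$ have the same reduction at a prime above $\ell$. By (S3), this reduction is the Frobenius image of that of $x_r$.

Let $y'\in H^1(M',\bT)$ be $U_p^{-r}$ applied to the Kummer class of $e[x']$. By Shapiro's lemma, it is represented by a cocycle $Y\colon G_M\to\bT[G]$, unramified outside $S\cup\{\ell\}$. Fix a cocycle for $y$. After changing $Y$ by a coboundary, we may assume that the augmentation of $Y$ is $T_\ell y$. Since $\theta(T_\ell)\equiv0\pmod{p^n}$, the cocycle $q_nY$ takes values in the augmentation ideal $I$ of $(\cO/p^n)[G]$. Fix a generator $\tau$ of $G$. As $p^n$ divides $\#G$, we have $I/I^2\cong\cO/p^n$ with $\tau-1\mapsto1$. We obtain a cocycle
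\[
z_M\colon G_M\to(\cO/p^n)(\eta),
\]
and we define $z$ to be the corestriction to $K$ of its image in $R(\Theta)$.

For (a), work at any prime of $M$ above $\ell$. Lift $\tau$ to tame inertia, and choose a Frobenius $\phi$ that fixes $M'$. It acts on $\bT$ as $\Fr^2$. Put $u=y(\phi)$. The class $y'$ is unramified, with $y'(\phi)\equiv\Fr u$ modulo $(\Fr^2-1)\bT$. Hence there is $m\in\bT[G]$ such that
\[
Y(\phi)=\Fr u\otimes\sum_{g\in G}g+(\phi-1)m,\qquad Y(\tau)=(\tau-1)m.
\]
Let $m_0$ be the augmentation of $m$. The first equation and (S3) give
\[
(\Fr^2-1)m_0=\big(T_\ell-(N\ell+1)\Fr\big)u=-N\ell\,\Fr^{-1}(\Fr^2-1)u.
\]
By the Weil bounds, $\Fr^2-1$ is injective on $\bT$. So $m_0=-N\ell\,\Fr^{-1}u$, and the second equation gives
\[
z_M(\tau)=q_n(m_0)=\eta(\ell)^{-1}q_n(y(\phi)).
\]
The element $\tau\in G$ and the sign $\eta(\ell)\bmod p^n$ are the same at all the primes of $M$ above $\ell$. Corestriction gives (a).

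For (b), note that $w$ splits completely in $M/K$ and that $\eta_1$ is trivial on $G_{K_w}$. At each prime above $w$, the cocycle $z_M$ is therefore a homomorphism $G_{K_w}\to\cO/p^n$. Its values on inertia are killed by $Nw^2-1$, so they vanish in $R$ when $n$ is large.

For (c), let $u\mid v\mid p$. Kummer classes lie in the Bloch--Kato subgroup $H^1_f$, and for an unramified representation $H^1_f$ consists of the unramified classes \cite[\S3]{BK90}. By (S2), the torsion-free module $\bT/\bT^+$ becomes unramified over a finite abelian extension of $K_u$. Since $M'/K$ is abelian, $Y$ therefore maps the commutator subgroup of $G_{K_u}$ into $\bT^+[G]$. By (S2) and \eqref{eq:chars}, $q_n(\sigma_vx)=\eta_1(\sigma_v)q_n(x)$ for $x\in\bT^+$. If $\eta=\eta_2$, it follows that $b_1q_n(\bT^+)=0$. This applies to every conjugate of $G_{K_u}$, so (c) follows by corestriction.
\end{proof}

\subsection{Torsionness of the second cohomology group}\label{sec:H2}

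In this subsection, $\cR$ denotes $\Lambda$ or $\Omega$. We allow $\cR=\Omega$ only if \ref{dec} holds and $\varphi$ has order prime to $p$.

\begin{proposition}\label{prop:descent}
Let $x\in H^1(G_{K,S},\cR(\Theta^*))$. Then $x$ is torsion in each of the following cases.
\begin{itemize}
\item[(1)] We have $\eta=\eta_1$, the class $x$ is unramified at $w$, and its localizations above $p$ are torsion.
\item[(2)] We have $\eta=\eta_2$ and $\cR=\Lambda$, and the localization of $x$ at $w$ is torsion.
\end{itemize}
\end{proposition}

\begin{proof}
Let $u$ lie above $v\in S$, with $v\nmid p$ and $v\ne w$. If $v$ splits in $K$, then $\Psi$ is non-trivial on $G_{K_u}$. Otherwise $\varphi$ and $\varphi^c$ are ramified at $u$. In both cases, \eqref{eq:chars} and Lemma~\ref{lem:basic}(b) show that $H^1(K_u,\cR(\Theta^*))$ is torsion. In case (2), $\Theta$ is non-trivial on $G_{K_u}$ for $u\mid p$. So the classes $z$ of Proposition~\ref{prop:derived} are killed at $u$ by a fixed non-zero element of $\Lambda$, by Lemma~\ref{lem:basic}(c). In case (1), both $x$ and $z$ are unramified at $w$.

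Consequently, there is a non-zero $b\in\cR$, independent of $R$, $n$ and $\ell$, that kills the local Tate pairings of $z$ and $x$ at all primes above $S$. At $\fl$, the modules $R(\Theta)$ and $R(\Theta^*)$ are trivial and $x$ is unramified, so the local pairing is a unit times $z(\tau)x(\Fr^2)$. The sum of all the local pairings is zero. Hence, for every finite quotient $R$ of $\cR$ and all large $n$,
\begin{equation}\label{eq:recip}
b\,\kappa(\Fr^2)\,x(\Fr^2)=0\quad\text{in $R$, for all }\ell\in\cL_n.
\end{equation}

Let $A=\Gal(\overline K/K^{\mathrm{ab}})$. The cocycles $\kappa$ and $x$ restrict to homomorphisms $A\to\cR$. Define homomorphisms $\kappa^+,x^+\colon A\to\cR$ by
\[
\kappa^+(g)=\kappa((cg)^2)=\kappa(cgc)+\kappa(g),\qquad x^+(g)=x(cgc)+x(g).
\]
By Chebotarev's theorem, $cg$ is a limit of Frobenius elements at primes of $\cL_n$. So \eqref{eq:recip} gives $b\,\kappa^+(g)x^+(g)=0$ in every $R$, and hence in the domain $\cR$. As $A$ is not a union of two proper subgroups, $\kappa^+=0$ or $x^+=0$.

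Under conjugation by $G_K$, the homomorphisms $\kappa|_A$ and $g\mapsto\kappa(cgc)$ transform by $\Theta$ and $\Theta^c$. These characters are distinct, since $\Psi^c=\Psi^{-1}$. So $\kappa^+=0$ would give $\kappa|_A=0$, contrary to Lemma~\ref{lem:basic}(c) and Corollary~\ref{cor:nontorsion}. Thus $x^+=0$, and the same argument shows that $x$ is torsion.
\end{proof}

\begin{corollary}\label{cor:orientation}
We have $\eta=\eta_1$, so that $\Theta=\varphi\Psi$.
\end{corollary}

\begin{proof}
Suppose that $\eta=\eta_2$. By the global Euler characteristic formula, $H^1(G_{K,S},\Lambda(\Theta^*))$ has rank at least $d\ge2$. By Lemma~\ref{lem:basic}(b), $H^1(K_w,\Lambda(\Theta^*))$ has rank at most $1$. So some non-torsion class has torsion localization at $w$. This contradicts Proposition~\ref{prop:descent}(2).
\end{proof}

\begin{theorem}\label{thm:main}
Let $\varphi$ be a character of $G_K$ of finite order. Let $\cR=\Lambda$, or let $\cR=\Omega$ and assume that \ref{dec} holds and that $\varphi$ has order prime to $p$.
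\begin{itemize}
\item[(a)] A class in $H^1(G_{K,S_\varphi},\cR(\varepsilon\varphi^{-1}\Psi^{-1}))$ is torsion if its localizations above $p$ are torsion.
\item[(b)] The $\cR$-module $H^2(G_{K,S_\varphi},\cR(\varphi\Psi))$ is torsion.
\end{itemize}
\end{theorem}

\begin{proof}
Since $w\notin S_\varphi$, part (a) follows from Corollary~\ref{cor:orientation} and Proposition~\ref{prop:descent}(1). Poitou--Tate duality over $\cR$ (see \cite[\S5.4]{Nek06}) then shows that the kernel of
\[
H^2(G_{K,S_\varphi},\cR(\varphi\Psi))\longrightarrow\bigoplus_{u\mid S_\varphi}H^2(K_u,\cR(\varphi\Psi))
\]
is torsion. By Lemma~\ref{lem:basic}(b), it remains to see that $\varepsilon\varphi^{-1}\Psi^{-1}$ is non-trivial on each $G_{K_u}$. For $\cR=\Lambda$, this holds because $\varepsilon$ has infinite order there. For $\cR=\Omega$, either $\Psi$ is non-trivial on $G_{K_u}$, or $u\nmid p$ and $\varphi\bmod\varpi$ is ramified at $u$.
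\end{proof}

\subsection{Proofs of Theorems~\ref{thmA} and \ref{thmB}}

If a module $M$ is unramified outside a set $\Sigma$ containing the primes above $p$, and $\Sigma'\supset\Sigma$ is finite, there is an exact sequence
\begin{equation}\label{eq:excision}
\bigoplus_{u}\frac{H^1(K_u,M)}{H^1_{\mathrm{ur}}(K_u,M)}\to H^2(G_{K,\Sigma},M)\to H^2(G_{K,\Sigma'},M)\to\bigoplus_uH^2(K_u,M),
\end{equation}
where $u$ runs over the primes above $\Sigma'\setminus\Sigma$. The same holds over finite extensions of $K$.

\begin{theorem}\label{thm:WL}
If $L/K$ is a finite abelian extension, then $H^2(G_{L_\infty,p},\Qp/\Zp)=0$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the union of the sets $S_\varphi$ over the characters $\varphi$ of $\Gal(L/K)$. By Theorem~\ref{thm:main}(b), Lemma~\ref{lem:basic}(b) and \eqref{eq:excision}, each $H^2(G_{K,\Sigma},\Lambda(\varphi\Psi))$ is torsion. After inverting $p$, their sum is $H^2(G_{L,\Sigma},\Lambda(\Psi))$ by Shapiro's lemma, so this module is torsion.

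For a prime $u\nmid p$ of $L$, every class in $H^1(L_u,\Lambda(\Psi))$ is unramified, because $\Lambda(\varepsilon^{-1}\Psi)$ has no Frobenius invariants. By \eqref{eq:excision}, $H^2(G_{L,p},\Lambda(\Psi))$ is torsion as well.

Let $\Lambda^\vee$ be the Pontryagin dual of $\Lambda$, which is a divisible $\Lambda$-module. Since $G_{L,p}$ has $p$-cohomological dimension at most $2$,
\[
H^2(G_{L,p},\Lambda^\vee(\Psi))=H^2(G_{L,p},\Lambda(\Psi))\otimes_\Lambda\Lambda^\vee=0.
\]
By Shapiro's lemma, the left side is a sum of copies of $H^2(G_{L_\infty,p},\Qp/\Zp)$.
\end{proof}

\begin{theorem}\label{thm:mu}
Assume \ref{dec}. If $L/K$ is abelian of finite degree prime to $p$, then $X(L_\infty)/p$ is a torsion $\F_p[[\Gamma]]$-module.
\end{theorem}

\begin{proof}
We have $\Gal(L_\infty/K)=\Gal(L/K)\times\Gamma$. Write $X(L_\infty)=\Gal(H_\infty/L_\infty)$. If the assertion fails, there exist a character $\chi\colon\Gal(L/K)\to\F^\times$ and a non-zero continuous $G_K$-equivariant homomorphism
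\[
h\colon X(L_\infty)\longrightarrow\Omega(\chi\Psi^{-1}).
\]
Let $\varphi$ be the Teichm\"uller lift of $\omega\chi^{-1}$. Fix $\sigma\in\Gal(H_\infty/K)$ with $\Psi(\sigma)\ne1$, and put
\[
x(g)=h(\sigma g\sigma^{-1}g^{-1})\qquad(g\in\Gal(H_\infty/K)).
\]
This is a cocycle with values in $\Omega(\varepsilon\varphi^{-1}\Psi^{-1})$. Its restriction to $X(L_\infty)$ is $(\chi\Psi^{-1}(\sigma)-1)h\ne0$, so its class is not torsion.

The inertia groups of $H_\infty/K$ away from $p$ have order prime to $p$, so $x$ is unramified outside $S_\varphi$. Let $u\mid p$. The decomposition group of $H_\infty/K$ at $u$ is abelian, because $H_\infty$ is unramified over the abelian extension $L_\infty$ of $K$. By \ref{dec} and Lemma~\ref{lem:basic}(a), $\Psi$ is non-trivial on this group. The localization of $x$ at $u$ is therefore torsion by Lemma~\ref{lem:basic}(c). This contradicts Theorem~\ref{thm:main}(a).
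\end{proof}

\subsection{An application: \texorpdfstring{$\Zp$}{Zp}-extensions with vanishing \texorpdfstring{$\mu$}{mu}-invariant}

We now take $\cP$ to be the set of all primes above $p$, so that \ref{dec} holds. Let $\widetilde K$ be as in Theorem~\ref{thmC} and put $\widetilde\Gamma=\Gal(\widetilde K/K)\cong\Zp^{d+1}$. The $\Zp$-extensions of $K$ inside $\widetilde K$ are parametrized by $\mathbb P^d(\Qp)$, which we give its $p$-adic topology.

\begin{theorem}\label{thm:generic}
Let $L/K$ be a finite Galois extension whose Galois group has a normal $p$-subgroup with abelian quotient. Then $\mu(LK'/L)=0$ for all $K'$ in a dense open subset of $\mathbb P^d(\Qp)$.
\end{theorem}

\begin{proof}
The vanishing of $\mu$ descends to subfields, so we may assume that $\mu_p\subset L$. Every simple $\F[\Gal(L/K)]$-module is the reduction of a character $\varphi$ of order prime to $p$. For a quotient $\Gamma'$ of $\widetilde\Gamma$, put
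\[
H_\varphi(\Gamma')=H^2(G_{K,S_\varphi},\F[[\Gamma']](\varphi)),
\]
with the tautological action on $\F[[\Gamma']]$. As the cohomological dimension is at most $2$, we have $H_\varphi(\Gamma')=H_\varphi(\widetilde\Gamma)\otimes\F[[\Gamma']]$. By Theorem~\ref{thm:main}(b), $H_\varphi(\Gamma)$ is torsion. By Nakayama's lemma, some non-zero $f\in\F[[\widetilde\Gamma]]$ kills $H_\varphi(\widetilde\Gamma)$ for all these $\varphi$.

Consider the $\Zp$-extensions $K'$, with group $\Gamma'$, for which $f$ has non-zero image in $\F[[\Gamma']]$. They form an open set, and this set is dense. Indeed, in suitable coordinates, the images of $f$ near a given point are
\[
f\big(T,(1+T)^{a_1}-1,\dots,(1+T)^{a_d}-1\big),\qquad a_i\in p^m\Zp.
\]
These do not all vanish, by Strassmann's theorem over $\F((T))$ applied to one variable at a time. Let $\Sigma$ be the set of primes of $F$ that divide $p$ or lie below a prime ramified in $L/K$. No prime splits completely in $\widetilde K$. So we still have a dense open set after requiring that no prime above $\Sigma$ splits completely in $K'$.

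For such $K'$, the groups $H_\varphi(\Gamma')$ are finite. By \eqref{eq:excision} and local duality, they remain finite when $S_\varphi$ is replaced by $\Sigma$. The module $\F[\Gal(L/K)]\otimes\mu_p$ has a filtration whose quotients are reductions of the characters $\varphi$. By Shapiro's lemma, $\varprojlim_mH^2(G_{L_m,\Sigma},\mu_p)$ is therefore finite, where $L_m$ runs over the layers of $LK'/L$. By Kummer theory, this group contains the inverse limit of the $\Sigma$-class groups of the $L_m$ modulo $p$. Only finitely many primes of $LK'$ lie above $\Sigma$, so $X(LK')/p$ is finite.
\end{proof}

\end{document}
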